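\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,latexsym}
\title{A metallic phase for two-dimensional random operators with odd time reversal symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}
\newtheorem{defini}{Definition}
\newtheorem{proposi}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\bf P}}
\newcommand{\EE}{{\bf E}}
\newcommand{\Pp}{{\cal P}}
\newcommand{\Ll}{{\cal L}}
\newcommand{\Ee}{{\cal E}}
\newcommand{\Ff}{{\cal F}}
\newcommand{\Bb}{{\cal B}}
\newcommand{\Jj}{{\cal J}}
\newcommand{\cl}{{\rm cl}}
\newcommand{\HS}{{\rm HS}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\eop}{\hfill$\Box$\vspace{.2cm}}

\begin{document}
\maketitle

\begin{abstract}
A nearest-neighbor operator on the square lattice with independent on-site disorder, odd time reversal symmetry and a large but fixed number of orbitals is shown to have purely continuous spectrum in an interval of energies. For this model, this establishes the two-dimensional metal predicted by Hikami, Larkin and Nagaoka. The disorder is revealed one Kramers pair at a time. Each step is a scalar M\"obius transformation, and its mean effect on the conductivity has a positive spin part and a negative charge part. A multiscale analysis shows that the spin part dominates on all scales.
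\end{abstract}

\section{Introduction}

The random operator studied here acts on $\ell^2(\ZZ^2,\CC^4\otimes\CC^N\otimes\CC^2)$. A basis of $\CC^4$ is labeled by the four unit vectors $e$ of the lattice, $N$ is the number of orbitals per direction and $\CC^2$ is the spin. The operator is
\begin{equation}
\label{eq-H}
H=F+V,\qquad (F\psi)(X,e)=\psi(X+e,-e),\qquad V=i(1+W)(1-W)^{-1},
\end{equation}
where $W=\bigoplus_{X\in\ZZ^2}W_X$. Let $\Jj$ be the symplectic unit acting on the spin and $a^\sharp=\Jj a^t\Jj^*$ the dual of a matrix. The $W_X$ are drawn independently from the circular symplectic ensemble, that is, distributed as $OO^\sharp$ with $O$ Haar distributed on U$(8N)$. Thus the on-site potentials are independent self-dual matrices from the Cauchy (or Lorentzian) ensemble \cite{Bro}, and $H^\sharp=H$. This is the odd time reversal symmetry of an electron with spin-orbit coupling. We also treat $U=FW$, which describes a square network of chaotic quantum dots in the same symmetry class.

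\begin{theo}
\label{theo-main}
For every $E_0>0$ there is an $N_0$ such that for every $N\geq N_0$ the following holds almost surely.

\vspace{.1cm}
\noindent {\rm (i)} The spectrum of $H$ is $\RR$, and it is purely continuous in $[-E_0,E_0]$.

\vspace{.1cm}
\noindent {\rm (ii)} The spectrum of $U$ is purely continuous.
\end{theo}

The proof also shows that a scale-dependent conductivity tends to infinity (Theorem~\ref{theo-ind}), and that the probability of transmission from a point to distance $R$ decays more slowly than any power of $R$ (Proposition~\ref{prop-escape}). It does not decide whether the continuous spectrum is singular, which we expect. Neither does it give the exact logarithmic law for the conductivity, or cover small $N$ or other laws of the potential.

Scaling theory predicts localization in two dimensions without spin-orbit coupling \cite{AALR}. Hikami, Larkin and Nagaoka found in 1980 that spin-orbit coupling reverses the sign of the first quantum correction \cite{HLN}, so that a good conductor should remain one on all scales. This is well supported numerically \cite{EM}, but we know of no earlier proof for any short-range model with independent disorder. Rigorous two-dimensional delocalization results concern finite scales tied to a small parameter \cite{BDH,DYYY}, or transport at quantum Hall transition energies \cite{GKS}. Neither kind excludes pure point spectrum. For the spinless Anderson model, recent preprints obtain pure point spectrum in two dimensions \cite{OA2} and absolutely continuous spectrum in three and more \cite{OA1}. In the latter case the errors decrease like a power of the scale. In two dimensions there is no such gain, and the sign of the correction has to be controlled on infinitely many scales.

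Our starting point is the work of Sadel and Schulz-Baldes on wires \cite{SS}. There odd time reversal symmetry obstructs localization, and the Green matrix of a Kramers pair is a multiple of the identity, so that a perturbation of rank two obeys the formulas of rank one. We apply this to the reflection matrix of each random Kramers pair in the plane. It makes the formulas of Lemma~\ref{lem-alg} exact and produces the indefinite form $\Psi$ which drives antilocalization. The last step is their spectral averaging over a Kramers pair, which goes back to \cite{SW,JL}.

Several other ideas are borrowed. Ports, the energy identity for closing a spinless port, and hierarchies of sparse ports appear in \cite{OA2}. The control of fourth moments of rows together with a Laplacian, the resetting of the diagonal and the delayed clearing of bad regions appear in \cite{OA1}. A Brownian interpolation of Cauchy potentials is studied in \cite{Sab}. The matrix martingale in Section~\ref{sec-conc} is that of Kyng and Sachdeva \cite{KS}, and we use multiscale analysis \cite{FS} and fractional moments \cite{AM}.

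Sections~\ref{sec-alg} to \ref{sec-fields} provide the tools and Section~\ref{sec-ind} sets up an induction over scales. Sections~\ref{sec-hole} and \ref{sec-BM} show that a good conductor is reproduced on the next scale up to small errors. Section~\ref{sec-WAL} shows that its conductivity increases, and Section~\ref{sec-spec} concludes.

\section{Scattering matrices with Kramers ports}
\label{sec-alg}

Both eigenvalue problems reduce to
\begin{equation}
\label{eq-net}
\varphi=\Gamma W\varphi,\qquad \Gamma=\alpha+\beta F\ \mbox{ unitary}.
\end{equation}
For $U\varphi=\zeta\varphi$ take $\Gamma=\bar\zeta F$. For $H\psi=E\psi$ put $\psi=(1-W)\varphi$ and $\Gamma=(F-E-i)(F-E+i)^{-1}$. As $F^2=1$, this has the stated form with $|\beta|^2=4/(4+E^4)$. Moreover $2i\varphi=(E-F+i)\psi$, so $\varphi\in\ell^2$ if and only if $\psi\in\ell^2$. We fix $\Gamma$. Constants may depend on a lower bound for $|\beta|$.

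Equation \eqref{eq-net} describes a network with scatterers at the vertices and at the midpoints of the edges, joined by half-edges. By invariance of Haar measure we may write $W_X=O_X\omega O_X^\sharp$, where $O_X$ is Haar distributed and $\omega$ multiplies each of the $4N$ spin spaces $\CC^2$ by an independent uniform phase $\omega_x$. These spin spaces are the {\it ports}. A port is {\it closed} if the wave is reflected there with the factor $\omega_x$. It is {\it open} if the wave leaves the network and an external wave enters in its place. In a bounded region the outgoing half-edges are {\it leads}, regarded as ports which are never closed. The scattering matrix $S$ between the open ports is unitary, with $2\times2$ blocks satisfying $S_{yx}=S_{xy}^\sharp$.

For $2\times2$ matrices put $\tau=\frac12{\rm Tr}$ and $|a|^2=\tau(a^*a)$. Since $a^\sharp=2\tau(a)-a$, self-duality gives the basic fact
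$$
S_{xx}=s_x{\bf 1},\qquad s_x\in\CC.
$$
Define the hermitian form
$$
\Psi(a,b)=-\tau(a^{\sharp*}b)=\tau(a^*b)-2\,\overline{\tau(a)}\,\tau(b),\qquad \Psi(a)=\Psi(a,a).
$$
It is negative on scalars and positive on traceless matrices.

The matrix $P=(c_{xy})$ with $c_{xy}=|S_{xy}|^2$ is symmetric and stochastic. Its rows are denoted by $c_x$. A function $h$ from the ports to the $2\times2$ matrices is identified with a block diagonal matrix. We put $\la h,h'\ra=\sum_x\tau(h_x^*h'_x)$, write $\|h\|$ for the norm, and set
$$
\Pp h(x)=\sum_yS_{xy}h_yS_{xy}^*,\qquad \Ll=1-\Pp,\qquad K_h=ShS^*-h,
$$
$$
\Ee(h)=\Re\la h,\Ll h\ra=\tfrac12\sum_{x,y}|[S,h]_{xy}|^2 .
$$
The map $\Pp$ preserves positivity and scalar constants and is a contraction, so $\|\Ll h\|^2\leq2\Ee(h)$. The diagonal of $K_h$ is $-\Ll h$. Self-duality gives $\Ll^*h=(\Ll h^\sharp)^\sharp$. Hence the blocks of $\Ll$ on scalar and on traceless functions are self-adjoint, and these two subspaces are orthogonal for $\Ee$.

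\begin{lemma}
\label{lem-alg}
Close a port $j$ with $|s_j|<1$, put $w=\omega_j/(1-\omega_js_j)$, and mark the new objects by a prime. Then $\EE w=\EE w^2=0$, $\EE|w|^2=(1-|s_j|^2)^{-1}$, and:

\vspace{.1cm}
\noindent {\rm (i)} $S'_{xy}=S_{xy}+wS_{xj}S_{jy}$, and $\EE\Ll'$ is the Schur complement of $\Ll$ eliminating $j$.

\vspace{.1cm}
\noindent {\rm (ii)} For $K=K_u$ one has $K'_{xy}=K_{xy}+wS_{xj}K_{jy}+\bar wK_{xj}S_{yj}^*+|w|^2S_{xj}K_{jj}S_{yj}^*$.

\vspace{.1cm}
\noindent {\rm (iii)} For real scalar $u,v$,
$$
\la v,\Ll'u\ra-\la v,\Ll u\ra=-2\,\Re\bigl[w\,\tau((K_uvS)_{jj})\bigr]+|w|^2\,\Psi\bigl(\Ll v(j),\Ll u(j)\bigr).
$$

\noindent {\rm (iv)} If instead a set $I$ is closed and $\Delta$ is the change of $S$ on the other ports, then $\|\Delta\|\leq2$, ${\rm rank}\,\Delta\leq2|I|$, $\EE\Delta=0$ and $\EE\|\Delta v\|^2=\|1_ISv\|^2$ for every vector $v$ on those ports.
\end{lemma}

\pf Summing the multiple reflections gives (i). With $T=(1\;\;wS_{\cdot j})$ one has $TS=(S'\;\;\bar\omega_jwS_{\cdot j})$. Hence $K'=TKT^*$, which is (ii). As $(K_uS)_{jj}=[S,u]_{jj}=0$, both sides of (iii) are unchanged when a constant is added to $v$. For $v_j=0$ it follows by summing (ii). Finally, $S'$ is a bounded analytic function of the phases in the polydisc, so $\EE\Delta=0$. The variance then follows from unitarity of $S$ and $S'$.
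\eop

To {\it match} an open port $x$ with parameter $|z|<1$ means to put a lossless junction in front of it. This replaces $S_{yy'}$, $S_{yx}$ and $s_x$ by
\begin{equation}
\label{eq-match}
S_{yy'}+\frac{z\,S_{yx}S_{xy'}}{1-zs_x},\qquad \frac{\sqrt{1-|z|^2}}{1-zs_x}\,S_{yx},\qquad \frac{s_x-\bar z}{1-zs_x}.
\end{equation}
Closing the matched port with $\omega'$ is the same as closing the original one with $(\omega'+z)/(1+\bar z\omega')$. For uniform $\omega'$ the density of this phase is the Poisson kernel $p_z$.

\vspace{.2cm}
\noindent{\bf Conventions.} There is a large parameter $g$, of the order of the conductivity. Put
$$
\kappa=10^{-4},\quad \eta_0=g^{-\frac12+\kappa},\quad \epsilon_0=g^{-\frac12+2\kappa},\quad \theta=g^{-\frac12+3\kappa},\quad r=g^\delta .
$$
We write $X\prec Y$ if $|X|\leq r^CY$ with $C$ independent of $\delta$ and $g$. Only finitely many such $C$ occur, and $\delta>0$ is so small that always $C\delta<\kappa/100$. A quantity is {\it polynomial} if it is at most $g^C$, and {\it negligible} if it is $O(g^{-D})$ for every $D$. An event holds {\it with overwhelming probability} (w.o.p.) if its complement has negligible probability. Polynomially many such events can be intersected. Negligible errors are not displayed. By Lemma~\ref{lem-alg}(iv), closing a set on which $c_x$ has negligible weight leaves row and column $x$ unchanged w.o.p.

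\section{Closing many ports}
\label{sec-conc}

No geometry enters this section. A set of polynomially many ports is called {\it active}. Functions vanish on the other ports, and $\Pp$, $\Ll$ and $c_x$ are restricted to the active ones.

\begin{defini}
Let $\eta_0\leq\eta\leq\epsilon\prec g^{-\kappa}$. Then $S$ is $(\eta,\epsilon)$-flat if:

\vspace{.1cm}
\noindent {\rm (F1)} $\|c_x\|\leq\eta$ and $|S_{xy}|\leq\epsilon$ for active $x,y$.

\vspace{.1cm}
\noindent {\rm (F2)} $\|\Pp\mu\|\prec g^{-\kappa}\|\mu\|+g^{-1/2}\|\mu\|_1$ for all $\mu$.

\vspace{.1cm}
\noindent {\rm (F3)} Every $h$ is a sum $h_1+h_2$ with $h_2$ scalar and $\|h_1\|^2+g\|h_2\|_\infty^2\prec\Ee(h)$.
\end{defini}

By (F3) the traceless part of $h$ has norm $\prec\Ee(h)^{1/2}$. Therefore $\la h,\Ll h'\ra\prec\Ee(h)^{1/2}\Ee(h')^{1/2}$. When some active ports have been closed, $\Ll^\cl$ denotes the Schur complement of the initial $\Ll$ eliminating them, and $\|h\|_\Ee^2$ is the least initial energy of an extension of $h$ to them. For a set $I$ of active ports and real scalar $u$ put
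$$
[u]=\|u\|_\infty+\epsilon\,\Ee(u)^{1/2}+\sup\{|\la v,\Ll u\ra|:\ {\rm supp}\,v\subset I,\ \Ee(v)\leq1\}.
$$

\begin{theo}
\label{theo-conc}
Let $S$ be $(\eta,\epsilon)$-flat, fix $u,v$ with $[u],[v]\leq1$, and put $K=K_u$. Close $I$ in uniformly random order. Then w.o.p. the following holds after every step, for all remaining active $x,y$.

\vspace{.1cm}
\noindent {\rm (i)} $\|c'_x-c_x\|\prec g^{-\kappa/2}\eta$ on the remaining active ports, and $S'_{xy}-S_{xy}\prec\eta+\epsilon^2$. For a given inactive $y$ one has $S'_{xy}-S_{xy}\prec\epsilon$.

\vspace{.1cm}
\noindent {\rm (ii)} $\la h,(\Ll'-\Ll^\cl)h'\ra\prec\epsilon\|h\|_\Ee\|h'\|_\Ee$ and $\frac12\|h\|_\Ee^2\leq\Ee'(h)\prec\|h\|_\Ee^2$ for all $h,h'$. Moreover $\Pp'$ satisfies {\rm (F2)}.

\vspace{.1cm}
\noindent {\rm (iii)} $K'_{xy}-K_{xy}\prec\epsilon$.

\vspace{.1cm}
\noindent {\rm (iv)} Suppose that initially $(KvS)_{xx}\prec\epsilon$ and $K_{xy}\prec\epsilon$ for all active $x\neq y$. Then $(K'vS')_{xx}\prec\epsilon$ and $\la v,\Ll'u\ra-\la v,\Ll u\ra\prec\epsilon^{-1/2}$.
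\end{theo}

\pf We use Freedman's inequality \cite{Tro}. Consider a martingale of $d_1\times d_2$ matrices starting at $0$ with increments bounded by $B$. The probability that it reaches norm $t$ while both predictable quadratic variations are at most $q^2$ is at most $(d_1+d_2)\exp(-t^2/(2q^2+Bt))$. If $m$ ports remain to be closed, the next one is uniform among them, and $\sum1/m\leq C\log g$. So it suffices to bound, at each time, the sum over the possible $j$ of the drifts and of the squared centered increments. Only a factor $\log^3g$ is lost.

Let $Y_k$ be the difference between $\Ll$ after step $k$ and the Schur complement of its predecessor, extended by zero. By Lemma~\ref{lem-alg}(i) these are martingale differences. By induction $\Ll'$ is the Schur complement of $\Ll+\sum Y_k$. Stop when $\|c'_x\|>2\eta$ or $|S'_{xy}|>r\epsilon$ for some active $x,y$, or when the form $\sum Y_k$ has norm above $\frac12$ relative to $\Ee$. Until then $|w|\leq2$. By the Lax--Milgram lemma, harmonic extensions for $\Ll$, $\Ll+\sum Y_k$ and their adjoints have energy $\prec\|h\|_\Ee^2$. This gives the two bounds on $\Ee'$.

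Put $\gamma_j(h)^2=\min_{a\in\CC}\sum_yc'_{jy}|h_y-a|^2$, the sum running over all open ports. Expanding Lemma~\ref{lem-alg}(i), and using that the increment and its adjoint annihilate scalar constants, gives $|\la h,Y_kh'\ra|\leq C\gamma_j(h)\gamma_j(h')$. Now $\gamma_j(h)^2\prec\epsilon^2\Ee(h)$ by (F3). Treating the scalar and traceless parts separately gives $\sum_j\gamma_j(h)^2\prec\Ee(h)$. Freedman's inequality yields $\sum Y_k\prec\epsilon$ relative to $\Ee$. Evaluation on harmonic extensions proves the first claim of (ii).

Next, $\Pp^\cl\mu=\Pp\mu-\Ll f$, where $f$ is supported on the closed ports and solves $\Ll f=\Pp\mu$ there. By (F3), $\Ee(f)^{1/2}\prec\|\Pp\mu\|+g^{-1/2}\|\mu\|_1$. Thus (F2) holds for $\Pp^\cl$ and for $\Pp'$. In particular $\|P'c'_x\|\prec g^{-\kappa}\eta$.

The increment of $c'_{xy}$ is $2\Re[w\,\tau(S'^*_{xy}S'_{xj}S'_{jy})]+|w|^2|S'_{xj}S'_{jy}|^2$. Regard it as a vector in $y$. The first term is centered, and its squared norms sum over $j$ to at most $C\la c'_x,P'c'_x\ra\prec g^{-\kappa}\eta^2$. The second has total drift at most $C\|P'c'_x\|$, and its squared norms sum to at most $C\eta^4$. For $S'_{xy}$ the squared increments sum to at most $C\sum_jc'_{xj}c'_{jy}$. This is $O(\eta^2)$ for active $y$ and $\prec\epsilon^2$ for any $y$. This proves (i), and shows that w.o.p. the process is never stopped.

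The last term of $[u]$ bounds $\Ll^\cl u$ in $\ell^2$ on the remaining part of $I$. So (ii) gives $\sum_j|K'_{jj}|^2\prec1$ for $j$ in that set, and likewise for $v$. Also $\|K'\|\leq2$. In Lemma~\ref{lem-alg}(ii) the squares of the centered terms thus sum to $\prec\epsilon^2$, and the moduli of the last term to $\prec\epsilon$. This is (iii).

For (iv) drop the primes and put $B=K(v-v_j)S$ and $D=S^*(v-v_j)S$. Closing $j$ changes $(KvS)_{xx}$ by
$$
w(S_{xj}B_{jx}+B_{xj}S_{jx})+w^2S_{xj}B_{jj}S_{jx}+\bar w\,(K_{xj}+wS_{xj}K_{jj})(D_{jx}+wD_{jj}S_{jx}).
$$
The sequences $B_{jx},B_{xj},D_{jx},S_{jx},K_{jj}$ and $D_{jj}=(K_v)_{jj}^\sharp$ have $\ell^2$ norm $\prec1$ in $j$, while $S_{xj},K_{xj}\prec\epsilon$. So the squares of the terms with $w,w^2,\bar w$ sum to $\prec\epsilon^2$, and the moduli of the others to $\prec\epsilon$. Finally $\sum_j|(KvS)_{jj}|\prec\Ee(u)^{1/2}\Ee(v)^{1/2}\leq\epsilon^{-2}$, so $\sum_j|(KvS)_{jj}|^2\prec\epsilon^{-1}$. Lemma~\ref{lem-alg}(iii) gives the last claim.
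\eop

\section{Port fields, locality and conductivity}
\label{sec-fields}

Besides $O_X$ and the phases, each vertex carries independent auxiliary variables. A {\it field} with unit $\ell$ is a random choice of open ports, possibly matched, with the following properties. Lengths are measured in the unit $\ell$, and unit squares are centered at integer points.

\vspace{.1cm}
\noindent (a) Given a $\sigma$-algebra $\Ff$ which determines all scattering matrices, the phases of the open ports are independent and uniform. Closing them restores the original network.

\noindent (b) The state of a vertex is a function of the variables within distance $1$.

\noindent (c) The law is invariant under integer translations and rotation by $\pi/2$, and a unit square contains at most $g^5$ open ports.
\vspace{.1cm}

We also need a {\it rooted} version with a distinguished port $o$ at the origin. It agrees with the field beyond distance $1$ from the origin and satisfies (a) and (b), except that closing $o$ need not restore its original phase. All statements below cover both versions.

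A {\it frame} is the region between two concentric squares. For a frame $\Phi$, close all ports outside its middle third, and let $t_\Phi$ be the block of $S$ from the inner to the outer leads. The field is {\it regular} if $\log(N\ell)\leq g^2$ and
\begin{equation}
\label{eq-opaque}
\EE\,\|t_\Phi\|_\HS^{1/2}\leq g^{-1}
\end{equation}
for all frames with width in $[r^{1/2},3r^{1/2}]$ and inner radius in $[r^{1/2},g^5]$.

\begin{lemma}
\label{lem-local}
Let the field be regular.

\vspace{.1cm}
\noindent {\rm (i)} Let a region contain the box of radius $r$ around a unit square $Q$. W.o.p. the columns $x\in Q$ of its scattering matrix differ negligibly from those of the box, and have negligible weight beyond distance $r/2$.

\vspace{.1cm}
\noindent {\rm (ii)} In a frame of polynomial size and width at least $g^6$, let $t$ be the block of $S$ between the inner and the outer third, leads included. Then $\EE\|t\|_\HS^{1/2}$ is negligible.
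\end{lemma}

\pf For a contraction $B$ and a uniform phase $\zeta$,
\begin{equation}
\label{eq-Kolm}
\EE\,\|A_1(1-\zeta B)^{-1}A_2\|_\HS^{1/2}\leq C\,\|A_1\|_\HS^{1/2}\|A_2\|_\HS^{1/2}.
\end{equation}
For rank one this follows by polarization from Kolmogorov's bound $\EE|f(\zeta)|^{1/2}\leq\sqrt2|f(0)|^{1/2}$ for analytic $f$ with $\Re f\geq0$. The general case follows by testing with two independent Gaussian vectors.

Fill a zone around $Q$ with $k$ concentric frames as in \eqref{eq-opaque}, whose boundaries, the cuts, keep distance $2$ from the origin. All amplitudes are rational in the phases, without poles in the open polydisc. So the moment of order $\frac12$ of a vector of amplitudes can only grow when further ports are closed. Close those within distance $2$ of the zone which are not in a middle third. By (a) and (b), the frames and the interior are now independent. The matrices $W_X$ along a cut are independent of the rest and invariant under $W_X\mapsto aW_Xa^\sharp$ for unitary $a$. Hence a uniform phase can be inserted on each cut without changing the law.

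Adding a frame replaces the outgoing wave $t$ by $t_\Phi(1-\zeta B)^{-1}t$, up to a phase, where $B$ is a product of two reflection matrices. By \eqref{eq-opaque} and \eqref{eq-Kolm}, the wave from $x$ leaving the last frame has moment at most $(C/g)^k$. By the variance identity of Lemma~\ref{lem-alg}(iv), attaching any exterior through a uniform phase changes the column of $x$ by no more than this. We conclude that, on all ports which were not closed, the column differs negligibly from that of the system ending at the last cut. Using the two disjoint zones with radii $[r/8,r/4]$ and $[r/2,3r/4]$ gives (i).

For (ii), current conservation bounds $\|t\|_\HS^2$ by the total intensity on a contour in the middle of the frame, chosen away from the origin. By self-duality, the intensity in one channel is the squared norm of the wave which a unit source in the reversed channel sends to the inner third. Close all ports within distance $r$ of the source. The wave leaving this box is $t_0(1-\zeta B)^{-1}e$, where $\zeta$ is the overall phase of the adjacent $W_X$ and $t_0^*t_0\leq1-B^*B$. Its mean square is at most $1$. The argument above with $g^4$ frames gives the moment $(C/g)^{g^4}$. The contour has at most $e^{2g^2}$ channels.
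\eop

The {\it conductivity} $\sigma$ of a regular field is defined in the unrooted version by
$$
\EE\,m(Q)=\sigma{\bf 1},\qquad m(Q)=\tfrac12\sum_{x\in Q}\ \sum_{|y-x|\leq r/2}c_{xy}\,(y-x)\otimes(y-x),
$$
with $c_{xy}$ computed in the box of radius $r$ around $Q$. The mean is a scalar by (c). Let $L_1=g^{14}$, and let $\phi^\flat$ be the convolution of $\phi$ with a smooth radial mollifier of radius $L_1$.

\begin{lemma}
\label{lem-LLN}
In a region of polynomial size, w.o.p., all scalar $\phi,\psi\in H^1(\RR^2)$ supported at distance $3L_1$ from the complement satisfy
$$
\bigl|\la\psi^\flat,\Ll\phi^\flat\ra-\sigma\la\nabla\psi^\flat,\nabla\phi^\flat\ra\bigr|\leq g^{-1}\|\nabla\psi\|\,\|\nabla\phi\|.
$$
\end{lemma}

\pf The $m(Q)$ are $\prec g^5$ and have dependence range $3r$. By Hoeffding's inequality their average over each block of side $L_1^{1/2}$ differs from $\sigma$ by $\prec g^{-2}$, w.o.p. The root affects only $\prec1$ squares. Replacing $\nabla\phi^\flat$ by a constant on each block causes an $L^2$ error $CL_1^{-1/2}\|\nabla\phi\|$, even if the supremum over each enlarged block is taken. Lemma~\ref{lem-local}(i) concludes the proof.
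\eop

\section{The induction over scales}
\label{sec-ind}

We construct fields of level $n$, with unit $\ell_n$ and at most $g_n$ ports per unit square. At level $0$ all ports are open, $\ell_0=1$ and $g_0=4N$. At level $n$ write $g=g_n$, $\sigma=\sigma_n$ and
$$
L_1=g^{14},\qquad L_2=g^{15},\qquad b_0=2g^{30},\qquad M=2g^{1000}.
$$
Let $\|h\|_\circ^2=\inf_\psi(\|h-\psi\|^2+g\|\nabla\psi\|^2)$, where $\psi$ runs over the bilinear interpolations of finitely supported scalar functions on $\ZZ^2$. The first norm is a sum over ports and the second an integral. Let $\xi_1,\xi_2$ be the coordinate functions.

\begin{defini}
\label{def-good}
A unit square $Q$ is good if it contains at least $g/2$ open ports and the scattering matrix of the box of radius $10L_1$ around it satisfies:

\vspace{.1cm}
\noindent {\rm (G1)} $\|c_x\|\leq\eta_0$ and $|S_{xy}|\leq\epsilon_0$ for $x\in Q$ and all $y$.

\vspace{.1cm}
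\noindent {\rm (G2)} $\|\Pp\mu\|\leq g^{-1/5}\|\mu\|+g^{-1/2}\log g\,\|\tau\mu\|_1$ for $\mu$ supported in $Q$.

\vspace{.1cm}
\noindent {\rm (G3)} $\min_{a\in\CC}\sum_{x\in3Q}|h_x-a|^2\leq\log g\sum_{x,y\in3Q}|[S,h]_{xy}|^2$ for all $h$.

\vspace{.1cm}
\noindent {\rm (G4)} $|\la v,\Ll\xi_i\ra|\leq\theta\sqrt g\,L_1\|v\|_\circ$ for $v$ supported within distance $L_1$ of $Q$.
\end{defini}

Here is a criterion for (G3). Let $p$ be a symmetric nonnegative kernel on the ports of $3Q$ which is at least $c/g$ between adjacent squares. Suppose that on $3Q$
\begin{equation}
\label{eq-crit}
\|\Pp-p\tau\|=o(1),\qquad \|\Pp1_{3Q}-p1_{3Q}\|_\infty=o(1).
\end{equation}
Expanding the squares shows that the double sum in (G3) equals $2\sum_x(p1_{3Q})(x)|h_x|^2-2\la\tau h,p\,\tau h\ra+o(1)\|h\|^2$. If $\tau h$ has mean zero, this is at least $c'\|h\|^2$. So (G3) holds.

\vspace{.2cm}
\noindent{\bf The next level.} Consider a unit square centered at a point of $M\ZZ^2$ such that all squares within distance $10L_2$ are good. Test its ports in uniformly random order. For a port $x$ put $z=\bar s_x$, computed as in Definition~\ref{def-good}, and accept $x$ with probability $p_z(\omega_x)/2$. Rejected ports are closed. The first accepted port is matched with parameter $z$ and called a {\it survivor}, and the testing stops. Each test succeeds with probability $\frac12$, and the new phase of a survivor is uniform.

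Level $n+1$ is obtained by closing all ports except the survivors. If $k$ is an odd integer nearest to $\sqrt\sigma$, put $g_{n+1}=k^2$ and $\ell_{n+1}=kM\ell_n$. Then (a), (b) and (c) hold. In the rooted version the only candidate at the origin is $o$. If it is open and its neighborhood is good, it is matched without a test, and its untouched phase serves as its new phase.

The {\it probe field} of level $n$ is obtained from level $n$ without any matching. Choose a random port, if there is one, in each unit square centered at a point of $b_0(\ZZ+\frac12)^2$, and give it an exponential clock of rate $1$. Keep it open if the clock exceeds $t_0=\log g$, and close all other ports. This field has unit $2b_0g^2\ell_n$ and parameter $g$. Its conductivity is denoted by $\tilde\sigma_n$.

\begin{theo}
\label{theo-ind}
If $N$ is large, then for every $n$:

\vspace{.1cm}
\noindent {\rm (i)} The field of level $n$ is regular, and each square is bad with probability at most $M^{-10}$.

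\vspace{.1cm}
\noindent {\rm (ii)} $cg_n\leq\sigma_n\leq Cg_n$ and $g_n\geq c\max(N,n^{10/11})$.
\end{theo}

\noindent{\bf Proof for $n=0$.} Open vertices transmit nothing, so $t_\Phi=0$. One has $S=O^\sharp\Gamma O$ and $\sigma_0=|\beta|^2N$. Recall that a function of independent Haar unitaries of size $2g$, with Lipschitz constant $a$ for the Hilbert--Schmidt metric, deviates from its mean by $t$ with probability at most $Ce^{-cgt^2/a^2}$ \cite{MM}. So w.o.p. the entries of $S$, and the deviations of $\Pp1_Y(x)$ from its mean for each vertex $Y$, are at most $g^{-1/2}\log g$. This gives (G1). It also gives (G4), because $\tau\Ll\xi_i$ has sum zero over each vertex.

Let $p=|\alpha|^2/g$ within a vertex and $p=|\beta|^2/4g$ between neighbors. The second moments of the Haar and circular symplectic ensembles give $\|\EE\Pp-p\tau\|\leq C/g$. Split unit vectors $h,h'$, each on one vertex, into a part bounded by $g^{-1/4}$ and a part with $\ell^1$ norm at most $g^{1/4}$. The second parts contribute at most $Cg^{-1/4}\log^2g$ to $\la h,(\Pp-\EE\Pp)h'\ra$. For the first parts the Lipschitz constant is $Cg^{-1/4}$, so a deviation $g^{-0.22}$ has probability at most $C\exp(-cg^{1.06})$. A net with $e^{Cg\log g}$ points gives $\|\Pp-p\tau\|\leq Cg^{-0.22}$. This implies (G2) and \eqref{eq-crit}.
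\eop

\noindent{\bf Setting of the induction step.} Assume the theorem at level $n$. Take a box or frame of polynomial size, and in it a concentric box or frame $\Lambda$ at distance at least $30L_2$ from the boundary. The ports in $\Lambda$ are active. Condition on $\Ff$, and assume that the conclusions of Lemmas~\ref{lem-local} and \ref{lem-LLN} hold. Assume also that all squares within $20L_2$ of $\Lambda$ are good, except possibly for a {\it hole}. This is a set of bad squares of diameter at most $30L_1$, at distance at least $10L_2$ from $\Lambda^c$. Write $\Ll^0$ for the operator $\Ll$ of this state. By Lemma~\ref{lem-local}(i),
\begin{equation}
\label{eq-upper}
\la h,\Ll^0h'\ra\prec\|h\|_\circ\|h'\|_\circ .
\end{equation}

Now perform the tests in $\Lambda$. W.o.p. at most $r$ ports are rejected per square. By (G1) and \eqref{eq-match}, the remaining rows change by $\prec\epsilon_0$ in $\ell^2$ and the entries by $\prec\epsilon_0^2$, except that $s_x$ becomes $\prec\epsilon_0^2$ at each survivor. Hence (G1) to (G3) persist with twice the constants. If there is no hole, summing (G3) gives
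\begin{equation}
\label{eq-Poinc}
\|h-\psi\|^2+g\|\nabla\psi\|^2+g\|\psi\|_\infty^2\prec\Ee(h),
\end{equation}
where $\psi$ interpolates the means of $\tau h$ over unit squares. For the last term we used the planar inequality $\|\psi\|_\infty^2\leq C\log g\,\|\nabla\psi\|^2$. So the state is $(3\eta_0,3\epsilon_0)$-flat.

\section{Removal of a hole}
\label{sec-hole}

Let $B_\varrho$ be the box of radius $\varrho$ around a square of the hole.

\begin{proposi}
\label{prop-hole}
With probability at least $1-M^{-20}$, one reaches a $(3\eta_0,3\epsilon_0)$-flat state by closing ports in $B_{L_2/4}$, chosen adaptively. In it \eqref{eq-Poinc} holds for a suitable $\psi$, with the first norm restricted to the ports outside $B_{L_2/2}$.
\end{proposi}

\pf The ports of $B_\varrho$ are closed for growing $\varrho$, except for a set $Z\subset B_{\varrho+r}$ which is kept open and inactive. Initially $\varrho=40L_1$ and $Z$ consists of all ports in $B_\varrho$. Rows outside $B_{\varrho+r}$ are unchanged. So \eqref{eq-Poinc} holds with the first norm restricted to the outside of $B_{\varrho+2r}$, if $\psi$ is extended to the inside by reflection. We shall maintain
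\begin{equation}
\label{eq-front}
\|v\|^2\prec\Ee(v)\qquad\mbox{for $v$ supported on the active ports of }B_{\varrho+2r}.
\end{equation}
Initially this follows by chaining (G3) outwards through $\prec1$ squares.

These two inequalities imply (F3). Indeed, put $v=h$ if $h$ is traceless and $v=(|h|-\|\psi\|_\infty)_+$ if $h$ is scalar. Then $\Ee(v)\leq\Ee(h)$, and the outer part of $v$ has squared norm $\prec\Ee(h)$. Hence the inner part has energy $\prec\Ee(h)$, and \eqref{eq-front} applies to it.

\vspace{.1cm}
\noindent{\bf Passes.} A pass closes all active ports in $B_{\varrho'}$ for some $\varrho'\geq2\varrho$. The remaining active rows were unchanged before the pass. So (G3) and Theorem~\ref{theo-conc}(ii) give \eqref{eq-front} for $\varrho'$. By Theorem~\ref{theo-conc}(i), $(\eta,\epsilon)$ is replaced by $(2\eta_0+g^{-\kappa/3}\eta,\,2\epsilon_0+r^C(\eta+\epsilon^2))$. A bounded number of passes therefore turns any flat state into a $(3\eta_0,3\epsilon_0)$-flat one.

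\vspace{.1cm}
\noindent{\bf Spreading.} We claim that after one further pass, of suitable radius, the numbers $d_x=\sum_{y\in Z}c_{xy}$ for $x\notin Z$ satisfy w.o.p.
\begin{equation}
\label{eq-spread}
\|d\|^2\leq g^{-1/6}|Z|.
\end{equation}
Theorem~\ref{theo-conc}(i) gives $d_x\prec\epsilon_0^2|Z|$, and $\sum d_x\leq|Z|$. This settles the case $|Z|\leq g^{4/5}$.

Otherwise let $\varrho_i=2\varrho+2ri$. Let $u_i$ be the scalar function of least energy which is $1$ on all ports of $B_{\varrho+3r}$, including $Z$, and $0$ outside $B_{\varrho_i}$. Let $f_i$ be the restriction of $Pu_i$ to the outside of $B_{\varrho_i}$. Testing with $u_i+f_i/2$ gives $\Ee(u_{i+1})\leq\Ee(u_i)-\frac12\|f_i\|^2$. As $\Ee(u_0)\prec g$, some $i\leq g$ has $\|f_i\|\prec1$. Choose $\varrho'=\varrho_i$, and let $I$ be the set closed in this pass.

On $I\cap B_{\varrho+3r}$ the matrices $\Ll u_i=\Pp(1-u_i)$ are nonnegative. On the rest of $I$, $\Ll u_i$ is a traceless function $e$. By the adjoint of (G2) and by (G3), $\|e\|\prec g^{-1/5}\Ee(u_i)^{1/2}\prec g^{3/10}$. Let $v$ be $1$ on $Z$, $\Ll$-harmonic on $I$ and $0$ elsewhere, and put $v_1=\Ll_{II}^{-1}e$. Since $\Ll_{II}^{-1}$ preserves positivity, $0\leq v\leq u_i-v_1$. By (F3), $\Ee(v_1)^{1/2}\prec\|e\|$. Hence $\|\Pp v\|\prec g^{3/10}$ outside $B_{\varrho'}$.

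Let $\chi$ be a Lipschitz cutoff between $B_{2\varrho'}$ and $B_{3\varrho'}$, set to zero on $Z$. Then $\Ee(\chi)\prec g+|Z|$. On the remaining active ports of $B_{\varrho'+r}$ one has $\Ll^\cl\chi=\Pp v$ and $\tau\Ll'\chi=d$. Theorem~\ref{theo-conc}(ii) gives $\|d\|^2\prec g^{3/5}+\epsilon_0^2(g+|Z|)$, which proves \eqref{eq-spread}.

\vspace{.1cm}
\noindent{\bf Release.} Now close $Z$, and let $\Delta$ be the change of $S$. Let $t$ be the block of $S$ from the other ports to $Z$, and $\Pi$ the spectral projection of $t^*t$ on $[0,g^{-1/25}]$. If $e_x$ is the inclusion of the port $x$, Lemma~\ref{lem-alg}(iv) gives
$$
\|\Delta(1-\Pi)e_x\|^2\leq Cg^{1/25}d_x,\qquad \EE\|\Delta\Pi\|_\HS^2\leq2g^{-1/25}|Z|.
$$
Let the new $Z'$ consist of the ports with $\|\Delta e_x\|>g^{-\kappa}$. By \eqref{eq-spread}, at most $g^{-1/15}|Z|$ ports have $d_x>g^{-1/20}$. Markov's inequality for the others yields $\EE|Z'|\leq g^{-1/30}|Z|$. On the active ports outside $Z'$, the entries of $S$ and the operator $\Pp$ have changed by at most $Cg^{-\kappa}$. So (F2) and \eqref{eq-front} persist, and the state is flat with $\eta=\epsilon=Cg^{-\kappa}$.

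Repeat the three steps $10^6$ times and finish with passes. Initially $|Z|\leq g^{30}$, so $Z$ ends up empty except with probability $o(M^{-20})$. The final radius is $O(L_1)$.
\eop

\section{Comparison with Brownian motion}
\label{sec-BM}

We start from the flat state just obtained. Let $A$ be a set of open ports in $\Lambda$, of one of two kinds. Either $A$ consists of the survivors, and $b=M/2$. Or there is no hole, $A$ consists of some survivors and some of the ports chosen for the probe field, and $b=g^{30}$. In both cases $A$ is $b$-separated. Suppose that every point of $\Lambda$ is within a polynomial distance $b'$ of $A$, and continue $A$ outside $\Lambda$ by fictitious points with the same properties. Put $\lambda=\sqrt g\,b'$.

Let $\rho_x$ be the uniform probability density on the disc of radius $b/4$ around $x\in A$, and $\nu=\sum_x\rho_x$. For $h$ on $A$ define
$$
\phi_h=(\nu-\sigma\Delta)^{-1}\sum_x\tau(h_x)\rho_x,\qquad \bar P_{xy}=\la\rho_x,(\nu-\sigma\Delta)^{-1}\rho_y\ra,\qquad \bar\Ll=1-\bar P\tau,
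$$
where $\Delta$ is now the Laplacian. Then $\bar P$ is a positive semidefinite stochastic matrix. For every $\psi\in H^1$,
\begin{equation}
\label{eq-var}
\la h,\bar\Ll h'\ra=\sum_x\int\rho_x\,\tau\bigl((h_x-\phi_h)^*(h'_x-\psi)\bigr)+\sigma\la\nabla\phi_h,\nabla\psi\ra .
\end{equation}
In particular $\bar\Ee(h)=\la h,\bar\Ll h\ra$ is the minimum over $\phi$ of $\sum\int\rho_x|h_x-\phi|^2+\sigma\|\nabla\phi\|^2$. Poincar\'e's inequality on discs of radius $2b'$ gives $\nu-\frac\sigma2\Delta\geq cb'^{-2}$. By the Combes--Thomas estimate $\phi_h$ thus decays exponentially on the scale $\lambda$ away from the support of $h$, and
\begin{equation}
\label{eq-Pbar}
\bar P_{xy}\leq Cg^{-1}\log g,\qquad \sum_y\bar P_{xy}^2\leq Cg^{-1}\log g .
\end{equation}

\begin{lemma}
\label{lem-trial}
Functions $h$ on $A$ supported at distance $r^{1/8}\lambda$ from $\Lambda^c$ have extensions $\hat h=f+\mu$ to the active ports, linear in $h$, where $\mu$ is supported on $A$ and $f$ is scalar and constant near the hole and near each point of $A$. If $\bar\Ee(h)=\bar\Ee(h')=1$, then:

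\vspace{.1cm}
\noindent {\rm (i)} $\|f-\phi_h\|_\infty+\|\nabla f\|_\infty\leq g^{-5}$ and $\|\mu-\bar\Ll h\|\leq C/g$.

\vspace{.1cm}
\noindent {\rm (ii)} $\la v,\Ll\hat h-\mu\ra\prec\theta\,\Ee(v)^{1/2}$ for all $v$, and likewise for $\Ll^*$.

\vspace{.1cm}
\noindent {\rm (iii)} $\la\hat h',\Ll\hat h\ra-\la h',\bar\Ll h\ra\prec\epsilon_0^2$.
\end{lemma}

\pf Write $\phi=\phi_h$. From $-\sigma\Delta\phi=\sum(\tau h_x-\phi)\rho_x$ we get $\|\nabla\phi\|\leq Cg^{-1/2}$ and $\|\nabla^2\phi\|\leq C/(gb)$. Consider the boxes of radius $3L_2$ around the hole, the tested squares and the points of $A$. The embedding $H^1\subset L^4$ on the scale $b$ shows that the integral of $|\nabla\phi|^2$ over their union is at most $CL_2/b$. Obtain $f$ from $\phi^\flat$ by making it constant within distance $L_2$ of these centers, with cutoffs on the scale $L_2$. Then $\|f-\phi^\flat\|_\circ\leq g^{-6}$. Put $\mu=h-f$ on $A$. Morrey's inequality gives (i). For its second bound note that $\phi(x)-\la\rho_x,\phi\ra$ has $\ell^2$ norm at most $Cb\|\nabla^2\phi\|$, because the discs are centered.

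As $f$ is constant wherever the state was modified, $\Ll f=\Ll^0f$, and this vanishes there. Given $v$, take $\psi$ from \eqref{eq-Poinc}, and set $v=\psi$ on $B_{L_2/2}$ and on rejected ports. Then $\|v\|_\circ^2\prec\Ee(v)$, and $\la v,\Ll f\ra$ is unchanged. Normalize $\Ee(v)=1$. By \eqref{eq-upper} we may replace $f$ by $\phi^\flat$. Write
$$
v=\psi^\flat+\sum_B\chi_B\,(v-\psi^\flat)
$$
with a partition of unity subordinate to boxes $B$ of side $L_1$. Since $\|\psi-\psi^\flat\|_{L^2}\leq L_1\|\nabla\psi\|$, the squared $\circ$-norms of the summands add up to $\prec1$. On each $B$ replace $\phi^\flat$ by an affine function. By \eqref{eq-upper} the total error is $\prec\sqrt gL_1\|\nabla^2\phi\|$. Boxes meeting the hole contribute $\prec g^{-6}$, again by \eqref{eq-upper}. By (G4) the others contribute $\prec\theta\sqrt g\|\nabla\phi\|$. Lemma~\ref{lem-LLN} evaluates the term with $\psi^\flat$. So, up to an error $\prec\theta$,
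$$
\la v,\Ll f\ra\ \approx\ \sigma\la\nabla\psi,\nabla\phi\ra=\sum_x\int\rho_x\,\overline{\psi}\,(\tau h_x-\phi)\ \approx\ \sum_x\overline{\psi(x)}\,\tau(\mu_x)\ \approx\ \la v,\Pp\mu\ra .
$$
The second approximation uses $\sum\int\rho_x|\psi-\psi(x)|^2\leq C\log g\,\|\nabla\psi\|^2$. The third uses that $\Pp$ preserves the total trace, has range $r$ near $A$, and that $\|c_x\|\leq3\eta_0$. As $\Ll\hat h-\mu=\Ll f-\Pp\mu$, this is (ii). The extension commutes with $\sharp$, which gives the claim for $\Ll^*$.

In (iii) the cross terms vanish. Lemma~\ref{lem-LLN} gives $\la f',\Ll f\ra=\sigma\la\nabla\phi',\nabla\phi\ra+O(g^{-2})$, and $\la\mu',\Pp\mu\ra\prec\epsilon_0^2$ since $A$ is separated. Compare with \eqref{eq-var}, noting that the variances of $\phi$ on the discs sum to at most $C\|\nabla\phi\|^2$.
\eop

Let $\Lambda_1\subset\Lambda$ have distance $r^{1/4}\lambda$ from $\Lambda^c$, and close all its ports not in $A$. Call $h$ {\it interior} if its support has distance $r^{1/4}\lambda$ from $\Lambda_1^c$, and put $\la h\ra=\|h\|_\infty+\theta\,\bar\Ee(h)^{1/2}$.

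\begin{proposi}
\label{prop-BM}
W.o.p. the resulting state has the following properties.

\vspace{.1cm}
\noindent {\rm (i)} $\la h',(\Ll-\bar\Ll)h\ra\prec\epsilon_0\,\bar\Ee(h')^{1/2}\bar\Ee(h)^{1/2}$ for all interior $h,h'$.

\vspace{.1cm}
\noindent {\rm (ii)} For real scalar interior $h,h'$ fixed in advance, and $x,y\in A\cap\Lambda_1$,
$$
(K_h)_{xy}+\delta_{xy}\bar\Ll h(x)\prec\epsilon_0\la h\ra,\qquad (K_hh'S)_{xx}\prec\epsilon_0\la h\ra\la h'\ra,
$$
$$
\la h',(\Ll-\bar\Ll)h\ra\prec g^{1/4}\la h\ra\la h'\ra .
$$

\noindent {\rm (iii)} Let $d$ be a fixed pseudometric on all ports, bounded by the distance, such that before the closing the pairs with $d>2L_2$ have negligible total weight $\sum c_{xy}$. Then afterwards the pairs with $d>r^{1/4}\lambda$ have negligible total weight. In particular, the rows in $\Lambda_1$ have range $r^{1/4}\lambda$.
\end{proposi}

\pf By Lemma~\ref{lem-trial}(ii), $\hat h$ differs from the harmonic extension by $\prec\theta\bar\Ee(h)^{1/2}$ in the energy norm. So $\la h',\Ll^\cl h\ra$ differs from $\la\hat h',\Ll\hat h\ra$ by a relative error $\prec\theta^2$. Lemma~\ref{lem-trial}(iii) and Theorem~\ref{theo-conc}(ii) give (i). Next, $[\hat h]\prec\la h\ra$. Within the initial range of any port, $\hat h$ is a constant plus a function supported at one point of $A$, up to $g^{-3}\la h\ra$. Thus the first two bounds of (ii) hold initially at all active ports, with $\mu$ in place of $\bar\Ll h$. Theorem~\ref{theo-conc}(iii) and (iv) give (ii).

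For (iii) put $\varrho=r^{1/8}\lambda$, and let $j$ be a port to be closed. Let $h$ be a Lipschitz cutoff equal to $1$ within distance $\varrho$ of $j$ and $0$ beyond $2\varrho$, so that $\bar\Ee(h)\leq Cg$. Up to $o(1)$, the function $\hat h$ lies in $[0,1]$, equals $1$ near $j$ and vanishes beyond $3\varrho$. By Theorem~\ref{theo-conc}(iii), $\Ll\hat h(j)=o(1)$ as long as $j$ is open. Hence $c_j$ has weight $o(1)$ beyond distance $3\varrho$. Stop if this fails for some $j$.

Fix $k$ and let $D=\sum_{x,y}c_{xy}d(x,y)^k$. Closing $j$ increases $D$ in the mean by at most $C\sum c_{xj}c_{jy}d(x,y)^k$. Since $(a+a')^k\leq2a^k+2a'^k+C_k\min(a,a')^k$, this is at most $C\sum_yc_{jy}d(j,y)^k+C_k\varrho^k$, with $C$ independent of $k$. If $m$ ports remain to be closed, the mean increment is thus at most $CD/m+C_k\varrho^k$. So finally $\EE D\leq C_kg^C\varrho^k$. As $k$ is arbitrary, Markov's inequality proves (iii). For its last statement, collapse $\Lambda^c$ to a point.
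\eop

\begin{proposi}
\label{prop-step}
The field of level $n+1$ and the probe field of level $n$ satisfy \eqref{eq-opaque}. A square of level $n+1$ is bad with probability at most $M^{-15}$. If the two fields are regular, then $\sigma_{n+1}$ and $\tilde\sigma_n$ are both $(1+o(1))\sigma_n$.
\end{proposi}

\pf The frames and boxes in question contain at most $M^{2.1}$ old squares and at most $M^{2.2}$ old ports. W.o.p. one can take $b'=CM$ for the survivors and $b'=b_0g$ for the probe field, so $\lambda$ is at most a constant times the new unit.

For a frame, all old squares are good with probability $1-M^{-7}$. Let $\Lambda_1$ be its middle half, and let $d$ be the difference of the radial coordinates, truncated to the middle third. By Lemma~\ref{lem-local} and Proposition~\ref{prop-BM}(iii), the weight between the inner and outer thirds is negligible after the closing. By Lemma~\ref{lem-alg}(iv) it remains so when the other ports of these thirds are closed. On the exceptional event the rank bound gives $\|t_\Phi\|_\HS\leq\|t\|_\HS+CM^{1.1}$, with $t$ as in Lemma~\ref{lem-local}(ii). This proves \eqref{eq-opaque}.

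Now take the box which defines goodness of a new square. Old squares at distance above $25L_1$ are independent. So, except with probability $M^{4.2-20}$, the bad ones form a set of diameter at most $30L_1$. Choose $\Lambda$ with radius between $0.8$ and $0.9$ times that of the box, with boundary far from this set. Apply Propositions~\ref{prop-hole} and \ref{prop-BM} to the survivors, of which at most two are missing. Treating the ports outside $\Lambda_1$ afterwards does not affect the relevant rows.

Before the closing, the block of $S$ on the survivors is diagonal with entries $\prec\epsilon_0^2$. So Theorem~\ref{theo-conc}(i) gives $\|c_x\|\prec g^{-\kappa/2}\eta_0$ and $S_{xy}\prec\eta_0$, which implies (G1). Proposition~\ref{prop-BM}(i) and \eqref{eq-Pbar} give (G2). Since $\nu\leq CM^{-2}$, comparison with the Green function of $CM^{-2}-\sigma\Delta$ gives $\bar P\geq c/g$ on $3Q$. Parts (i) and (ii), with $h=1_{3Q}$, verify \eqref{eq-crit}, hence (G3).

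For (G4) use the new unit, and let $\psi$ be $\xi_i$ cut off between the radii $2L_1$ and $3L_1$. Then $\bar\Ee(\psi)\leq CgL_1^2$ and $\bar\Ee(v)\leq C\|v\|_\circ^2$. In \eqref{eq-var} for $\la v,\bar\Ll\psi\ra$ the gradient term is negligible, as $\psi$ is harmonic near the support of $v$. The sum is at most $CL_1\bar\Ee(v)^{1/2}$. So part (i) gives (G4), with $r^C\epsilon_0$ in place of $\theta$.

Finally, let $u$ be a fixed smooth real bump function dilated to the scale $L=M^2$, with $\|\nabla u\|=1$. From \eqref{eq-var} with $\psi=u$ and $\|\phi_u-u\|_{L^2}\leq C\lambda$ one obtains $\bar\Ee(u)=(1+o(1))\sigma$. With probability at least $\frac12$ all old squares in a box of radius $CL$ are good. Compare Proposition~\ref{prop-BM}(i) with Lemma~\ref{lem-LLN} for the new field.
\eop

\section{Weak antilocalization}
\label{sec-WAL}

The preceding estimates allow the conductivity to decrease slowly. This section excludes that. We compare consecutive probe fields, because one can pass between them by closing ports alone.

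\begin{proposi}
\label{prop-gain}
If the probe fields of levels $n$ and $n+1$ are regular, then $\tilde\sigma_{n+1}\geq\tilde\sigma_n+g^{-1/10}$.
\end{proposi}

\pf Use the unrooted fields. Let $u$ and $L$ be as in the last proof. Condition on the event that all squares in a box of radius $CL$ are good, and perform the tests. Let $A_\infty$ be the set of survivors which are open in the probe field of level $n+1$. Let $I_t$ consist of the ports chosen for the probe field of level $n$ whose clocks exceed $t$. The state at time $t$ has the open set $A_t=A_\infty\cup I_t$. Each port of $I_t$ is thus closed at rate $1$.

By Lemma~\ref{lem-LLN}, $\Ee(u)=\tilde\sigma_{n+1}+O(1/g)$ w.o.p. at time $\log^2g$, when $I_t$ is empty. Closing $A_\infty$ at time $t_0$ gives the probe field of level $n$. These ports are much further apart than the range at that time. By Lemma~\ref{lem-alg}(iii) their closing changes $\Ee(u)$ by at most $g^{100}M^{-2}$ in total. Hence $\Ee(u)=\tilde\sigma_n+O(1/g)$ w.o.p. at time $t_0$.

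\vspace{.1cm}
\noindent{\bf Estimates at a fixed time.} Write $X\lessapprox Y$ for $|X|\leq g^{C\kappa}Y$. All constants of this kind below are at most $100$. Let $b_t$ be the mean spacing of $A_t$. W.o.p. one can take $b'=rb_t$, and a disc of radius $\varrho\geq b_t$ contains $\prec\varrho^2/b_t^2$ points. Condition on $A_t$ and apply Proposition~\ref{prop-BM}. All functionals considered are polynomially bounded, so exceptional events do not affect their mean rates of change.

Put $K=K_u$, $\varkappa_x=K_{xx}$ and $a=\sqrt g\,b_t/L$. Each port is coupled to $\lessapprox g$ others, and $K$ is negligible outside a set of $\lessapprox g/a^2$ ports. Near a port $j$, the function $u$ can be replaced by a truncation $h$ of $u-u_j$ with $\la h\ra\lessapprox a$. Moreover $\|\bar\Ll u\|\leq Cg^{-1/2}$. To see this, use \eqref{eq-var} with $\psi=u$. Up to terms of order $gb'/L$, only the covariances of $\phi_h$ and $u$ on the discs remain, and they sum to at most $C\|\nabla\phi_h\|$. Therefore
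\begin{equation}
\label{eq-sizes}
S_{xy}\lessapprox g^{-1/2},\qquad K_{xy}\lessapprox g^{-1/2}a\ \ (x\neq y),\qquad \|\varkappa\|\lessapprox1 .
\end{equation}
For $i\neq j$ in $I_t$ put $m_{ji}=S_{ji}K_{ij}$ and $q^j_i=\tau(K_{ji}S_{ij})$, and set $q^j_i=0$ otherwise. Apply Proposition~\ref{prop-BM}(ii) with $h'=1_{I_t}\bar P_{x\cdot}$, for which $\la h'\ra\lessapprox1/g$, and sum the squares over $x$. This gives
\begin{equation}
\label{eq-white}
\|\bar P\,1_{I_t}\tau\varkappa\|\lessapprox g^{-1/4},\qquad \|\bar Pq^j\|\lessapprox g^{-1}a,\qquad\mbox{whereas}\quad\|q^j\|\lessapprox g^{-1/2}a .
\end{equation}
Finally $\|\Pp-\bar P\tau\|\lessapprox g^{-1/2}$. This means that, for any spin indices,
\begin{equation}
\label{eq-iso}
\Bigl\|\Bigl((S_{xy})_{\alpha\beta}\overline{(S_{xy})_{\gamma\delta}}-\tfrac12\delta_{\alpha\gamma}\delta_{\beta\delta}\bar P_{xy}\Bigr)_{x,y}\Bigr\|\lessapprox g^{-1/2}.
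\end{equation}

\noindent{\bf Three differential equations.} With sums over distinct indices in $I_t$, define
$$
X_1=\sum_j\Psi(\varkappa_j),\qquad X_2=\sum_{i,j}\Psi(m_{ji}),\qquad X_3=\tfrac12\sum_{i,j,k}\bar P_{ji}\bar P_{jk}|K_{ik}|^2 .
$$
These are $\lessapprox1$. Let $x_1,x_2,x_3$ be their means. We claim that, up to errors $\lessapprox g^{-1/4}$,
\begin{equation}
\label{eq-ODE}
\frac{d}{dt}\,\EE\,\Ee(u)=x_1,\qquad \dot x_1=-x_1+2x_2,\qquad \dot x_2\geq-2x_2+x_3 .
\end{equation}
Throughout, $\EE|w|^2$ may be replaced by $1$. The first equation is Lemma~\ref{lem-alg}(iii). The terms $-x_1$ and $-2x_2$ account for summands which disappear.

Closing $i$ changes $\varkappa_j$ by $wm_{ji}+\bar wm_{ji}^*+|w|^2S_{ji}\varkappa_iS_{ji}^*$. The first two terms produce $2X_2$. The pairing of the third with $\varkappa_j$ sums to $\lessapprox\|\varkappa\|\,\|\Pp1_{I_t}\varkappa\|\lessapprox g^{-1/4}$ by \eqref{eq-white}. The remaining products sum to $\lessapprox g^{-1/2}$ by \eqref{eq-sizes}. This is the second equation.

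Closing $k$ changes $m_{ji}$ by
$$
w(T_1+T_2)+\bar wT_3+|w|^2(T_4+T_5)+w^2S_{jk}S_{ki}S_{ik}(K_{kj}+\bar w\varkappa_kS_{jk}^*),
$$
where
$$
T_1=S_{jk}S_{ki}K_{ij},\qquad T_2=S_{ji}S_{ik}K_{kj},\qquad T_3=S_{ji}K_{ik}S_{jk}^*,
$$
$$
T_4=S_{jk}m_{ki}S_{jk}^*,\qquad T_5=S_{ji}S_{ik}\varkappa_kS_{jk}^* .
$$
There are $\lessapprox g^3/a^2$ relevant triples. Since $\EE w=\EE w^2=0$, \eqref{eq-sizes} shows that the mean changes of the $\Psi(m_{ji})$ add up to
$$
\sum_{i,j,k}\Bigl[\Psi(T_1)+\Psi(T_2)+\Psi(T_3)+2\Re\Psi(T_1,T_2)+2\Re\Psi(m_{ji},T_4+T_5)\Bigr]
$$
with an error $\lessapprox g^{-1/2}$. For $T_5$, sum over $k$ first. The matrix $S1_{I_t}\varkappa S^*$ has Hilbert--Schmidt norm $\lessapprox1$, and so has $(m_{ji})$. The extra factor $S_{ji}$ makes this contribution $\lessapprox g^{-1/2}$.

Each other term is a sum of monomials with two matrix entries on each side of the triangle $ijk$, and one side carries $S\bar S$. Fix the opposite vertex and replace that side according to \eqref{eq-iso}. By \eqref{eq-sizes} the error is $\lessapprox g^{-3/2}a^2$ per vertex, hence $\lessapprox g^{-1/2}$ in total. The replacement amounts to averaging $S_{xy}$ as an isotropic complex Gaussian matrix $G$ with $\EE|G|^2=\bar P_{xy}$. For any $2\times2$ matrix $Y$,
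\begin{equation}
\label{eq-sign}
\EE\,GYG^*=\bar P_{xy}\,\tau(Y),\qquad \EE\,\Psi(GY)=\bigl(\tfrac34-\tfrac14\bigr)\bar P_{xy}\,|Y|^2 .
\end{equation}
The second identity expresses that three spin components outweigh one charge component. By it, $\Psi(T_1)$ and $\Psi(T_2)$ become nonnegative, and two replacements turn $\sum\Psi(T_3)$ into $X_3$. By the first identity,
$$
\Psi(T_1,T_2)=-\tau\bigl(S_{kj}^*\,S_{ik}^*\,K_{ji}^\sharp S_{ji}\,S_{ik}\,K_{kj}\bigr)\ \longmapsto\ -\bar P_{ik}\,q^j_i\,\overline{q^j_k},
$$
$$
\Psi(m_{ji},T_4)\ \longmapsto\ -\bar P_{jk}\,\overline{q^i_j}\,q^i_k .
$$
Both sum to $-\sum_j\la q^j,\bar Pq^j\ra\lessapprox g^{-1/2}$ by \eqref{eq-white}. This proves \eqref{eq-ODE}.

\vspace{.1cm}
\noindent{\bf Lower bound on the source.} Let $\varrho=r^2\sqrt g\,b_{t_0}$, which exceeds the range of $K$ at time $t_0$. Let $X_4$ be the sum of $|K_{ik}|^2$ over distinct $i,k\in I_t$ with $|i-k|\leq\varrho$. Since $\sum_{x,y}|K_{xy}|^2=2\Ee(u)$, we have $X_4\geq cg$ at time $t_0$. By Lemma~\ref{lem-alg}(ii) the drift of $K$ has Hilbert--Schmidt norm $\lessapprox1$. By convexity, $\frac d{dt}\EE X_4\geq-2\,\EE X_4-g^{0.6}$. Hence $\EE X_4\geq cg^{1-2\kappa}$ for $t-t_0\in[\kappa\log g,\kappa\log g+1]$.

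At these times a disc of radius between $\varrho$ and $10\varrho$ contains w.o.p. at least $cg^{1-\kappa}$ points of $I_t$ and $\prec g^{1-\kappa}$ points of $A_t$. Let $G_D$ be the Dirichlet Green function of $-\sigma\Delta$ in the disc of radius $10\varrho$ around $j$. Pointwise, $(\nu-\sigma\Delta)^{-1}\geq G_D-G_D\nu G_D$. The second term contributes $\prec g^{-1-\kappa}$ to $\bar P$. Thus $\bar P_{ji}\geq c/g$ for $|i-j|\leq2\varrho$. It follows that $X_3\geq cg^{-1-\kappa}X_4$, so $x_3\geq cg^{-3\kappa}$ on this time interval.

Now solve \eqref{eq-ODE} from time $0$, using $x_3\geq0$. By time $t_0$ the initial values are damped by the factor $1/g$. Therefore $\EE\,\Ee(u)$ increases between the times $t_0$ and $\log^2g$ by at least $cg^{-3\kappa}-g^{-1/5}$.
\eop

\noindent{\bf Proof of Theorem~\ref{theo-ind}.} Suppose that the theorem holds up to level $n$, that the probe fields up to level $n$ are regular, and that $\tilde\sigma_{m+1}\geq\tilde\sigma_m+g_m^{-1/10}$ for $m<n$. As $\tilde\sigma_m$ is comparable to $g_m$, we have $g_m\leq Cg_n$ and $n\leq Cg_n^{11/10}$. So the units of level $n+1$ and of its probe field have logarithm at most $g_n^{3/2}$. Proposition~\ref{prop-step} gives (i) at level $n+1$, and $\sigma_{n+1}=(1+o(1))g_{n+1}$. Applied at level $n+1$, it shows that the next probe field is regular. Proposition~\ref{prop-gain} continues the induction, and summing its inequalities gives (ii). In particular $g_n\geq cN$ with a constant independent of $n$, so one choice of $N_0$ serves for all levels.
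\eop

\section{Absence of point spectrum}
\label{sec-spec}

We return to lattice units. Open the port $o$ only. Let $s_R$ be its reflection coefficient in the region consisting of the vertices in the box of radius $R$ and all adjacent edge scatterers. Then $T_R=1-|s_R|^2$ is the probability of transmission to the boundary.

\begin{proposi}
\label{prop-escape}
With probability at least $\frac12$ one has $T_R=R^{-o(1)}$ as $R\to\infty$.
\end{proposi}

\pf Use the rooted fields. Let $G$ be the event that at every level all squares within $10L_2$ of the origin are good. By Theorem~\ref{theo-ind}, $\PP(G^c)\leq\sum_ng_n^{-100}\leq\frac12$. Given $R$, let $n$ be the first level at which the spacing of the survivors exceeds $4R$. Then $n=o(\log R)$, because $g_n\to\infty$. Let $\Bb_R$ be generated by the $O_X$ and the phases $\omega_x$, $x\neq o$, in the box of radius $R$. These variables are known at level $n$.

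Let $s$ be the reflection coefficient at $o$ in the level $n$ box of Definition~\ref{def-good}, with $o$ open and its junctions removed. It is the conditional expectation at level $n$ of the same coefficient with all other ports closed. Averaging over the phases outside radius $R$ makes the exterior perfectly absorbing. Hence $\EE(s\,|\,\Bb_R)=s_R$. On $G$, the number $s$ is obtained from a number of modulus at most $\frac13$ by $n$ M\"obius maps with $|z|\leq\frac13$. So $1-|s|^2\geq2^{-n-1}$ there. Jensen's inequality gives
$$
T_R\ \geq\ \EE(1-|s|^2\,|\,\Bb_R)\ \geq\ 2^{-n-1}\,\PP(G\,|\,\Bb_R).
$$
By martingale convergence, the last factor has a positive limit almost surely on $G$.
\eop

Let ${\cal X}$ be the event that the infinite network with $o$ open has a square summable solution which does not vanish at $o$. It does not depend on $\omega_o$.

\begin{lemma}
\label{lem-01}
$\PP({\cal X})=0$.
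\end{lemma}

\pf A square summable solution carries no current to infinity. So its incoming and outgoing amplitudes at $o$ have equal norm, say $1$. The scattering relation of the box bounds $T_R$ by twice the squared norm of the solution on the leads. Thus $\sum_RT_R<\infty$ on ${\cal X}$, and $\PP({\cal X})\leq\frac12$ by Proposition~\ref{prop-escape}.

Fix the variables outside a box. The boundary values of the square summable exterior solutions form a finite-dimensional space. Matching them to the interior is a finite linear system, whose coefficients are real analytic on the connected manifold of interior variables. The dimension of its solution space is almost everywhere constant, and so is the dimension of the subspace vanishing at $o$. Hence ${\cal X}$ is a tail event up to null sets, and Kolmogorov's zero-one law applies.
\eop

\noindent{\bf Proof of Theorem~\ref{theo-main}.} The support of the law of $V_X$ contains all real scalars. So the usual Weyl sequences show that the spectrum of $H$ is almost surely $\RR$. By Lemma~\ref{lem-01} and Fubini's theorem, almost surely the set ${\cal N}$ of $E\in[-E_0,E_0]$ for which ${\cal X}$ occurs has Lebesgue measure zero. It does not depend on $\omega_o$.

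At the origin write $W_0=W'+\omega_oOe_oe_o^*O^\sharp$ and $D=(1-W')^{-1}$. By self-duality and unitarity, $e_o^*O^\sharp DOe_o$ is a scalar $\varsigma$ of modulus one, and
$$
(1-W_0)^{-1}=D+\frac{\omega_o}{1-\omega_o\varsigma}\,DOe_oe_o^*O^\sharp D .
$$
Thus $H=H'+\gamma B$, where $\gamma$ is a Cauchy variable and $H'$, $B$ do not depend on $\omega_o$. The matrix $B$ is self-adjoint, self-dual and of rank two, hence a multiple of the projection on a Kramers pair. The compression of the resolvent to this pair is a scalar. As in \cite[Section~8]{SS}, the rank one formula therefore applies, and the integral over $\gamma\in\RR$ of the spectral measure of the pair is a multiple of Lebesgue measure. So almost surely this spectral measure gives no weight to ${\cal N}$.

Let $\psi=(1-W)\varphi$ be an eigenfunction with energy in $[-E_0,E_0]$. If $\varphi$ does not vanish at $o$, the energy lies in ${\cal N}$. Also $B\psi\neq0$, because $e_o^*O^\sharp D\psi=(1-\omega_o\varsigma)\,e_o^*O^\sharp\varphi$. This has probability zero. The port $o$ was arbitrary, so almost surely every such $\varphi$ vanishes at all ports and is therefore zero. This proves (i).

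For $U$, the phase $\omega_o$ multiplies $U$ on a fixed two-dimensional subspace. The average over $\omega_o$ of the spectral measure of this subspace has no non-constant Fourier coefficients, so it is a multiple of Lebesgue measure on the circle. The same argument gives (ii).
\eop

\end{document}
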